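\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate,1]{label=\arabic*)}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rank}{rank}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bU}{\mathbb U}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Polynomial equations in weighted automata: Pisot's quotient and root problems over arbitrary alphabets}
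\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The functions computed by weighted automata over a number field form a ring under pointwise operations.
We determine which polynomial equations in one unknown can be solved in this ring.
There is a solution if and only if the equation can be solved for each word separately, inside one finitely generated ring of numbers.
This property is decidable, and an automaton for a solution is computable.
In particular, the Hadamard quotient theorem of Pourchet and van der Poorten and the root theorem of Zannier, both conjectured by Pisot, hold for noncommutative rational series.
The first of these answers a 1992 question of Allouche and Shallit on quotients of regular sequences.
\end{abstract}

\section{Introduction}

The functions computed by weighted automata over a field $K$, the \emph{$K$-rational series}, can be added and multiplied pointwise.
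In general they cannot be divided, and they have no roots: the length $|w|$ of a word is a rational series, but $1/(|w|+1)$ is not, and neither is any choice of $\pm\sqrt{|w|}$.
This raises the following problem.
\begin{itemize}
\item \emph{Solvable?} Given $K$-rational series $f_0,\dots,f_m$, is there a rational series $h$ such that, for every word $w$,
\begin{equation}\label{e:main}
  f_m(w)h(w)^m+\dots+f_1(w)h(w)+f_0(w)=0\,?
\end{equation}
\end{itemize}

Even the simplest equation is difficult.
Bell and Smertnig \cite{BS21}, proving a conjecture of Reutenauer, showed that three properties of a rational series $f$ are equivalent: its nonzero values lie in a finitely generated group; the series $1/f$, extended by zero, is rational; and $f$ is recognized by an unambiguous automaton.
They then computed the \emph{linear hull} of an automaton, and thereby decided whether it has an unambiguous or a deterministic equivalent \cite{BS23}.
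These problems, \emph{Unambiguous?} and \emph{Deterministic?}, both reduce to \emph{Solvable?} for equations $f^2h=f$ (Remark~\ref{r:unambiguous}).
Later work has addressed their complexity \cite{BLR24,JMP24} and higher degrees of ambiguity \cite{PS24}.

Over a one-letter alphabet, rational series are linear recurrence sequences, and \eqref{e:main} is the subject of two conjectures of Pisot.
By the \emph{Hadamard quotient theorem} of Pourchet and van der Poorten \cite{Pou79,vdP88,Rum88}, a quotient of two such sequences is again one if its values lie in a finitely generated ring.
Zannier \cite{Zan00} proved that a linear recurrence sequence of $m$-th powers in a number field is the $m$-th power of such a sequence.
Ferretti and Zannier \cite{FZ07} then treated all equations \eqref{e:main}, and Corvaja \cite{Cor07} obtained a geometric version for Zariski-dense subsemigroups of connected linear algebraic groups.
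See also \cite{Ger82} for early work on Hadamard quotients.

When Allouche and Shallit introduced $k$-regular sequences, which are rational series in the base-$k$ digits of $n$, they asked whether the quotient theorem holds for them \cite{AS92}.
To our knowledge this has remained open, as have the quotient and root problems for general automata over two or more letters.

We show that, over number fields, the one-letter criterion is correct for every alphabet, every automaton and every equation \eqref{e:main} (Theorem~\ref{t:main}).
We also show that \emph{Solvable?} is decidable (Theorem~\ref{t:decide}).
For instance, one can decide whether all outputs of a $\bQ$-automaton are squares, and this happens only if the automaton computes the square of a $\bQ$-rational series.

The one-letter theorems are our arithmetic input.
They give a solution along each family of words obtained by pumping finitely many factors.
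These solutions need not agree with each other, and finitely many such families never exhaust the words over two letters.
Our main contribution is a local-to-global principle that nevertheless produces a single automaton.
For this we study germs of rational series at profinite words.
We prove that an algebraic function of such germs is again such a germ if all its conjugates have finite rank at every cut of the profinite word (Proposition~\ref{p:criterion}).

\textbf{Notation.}
We fix a finite alphabet $\Sigma$ and a number field $K\subseteq\Qb$, and $\bN$ contains $0$.
For a field $F\subseteq\Qb$, a series $f\colon\Sigma^*\to F$ is \emph{$F$-rational} if $f(w)=u\mu(w)v$ for a row $u$, a column $v$ and a monoid homomorphism $\mu\colon\Sigma^*\to M_d(F)$, all over $F$.
The $\Qb$-rational series form a $\Qb$-algebra $\cH$ under pointwise operations.
It contains the characteristic series $1_L$ of every regular language $L$, and its $K$-valued elements are $K$-rational; see \cite{BR11}.

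All tensor products are over $\Qb$.
As $\Qb$ is algebraically closed, a tensor product of domains is a domain, and a tensor product of normal (integrally closed) domains is normal.

\section{Main results: A criterion for Solvable? and its decidability}\label{s:main}

We write \eqref{e:main} as $P(h)=0$ with $P=\sum_i f_iY^i\in\cH[Y]$, and put $P(w,Y)=\sum_i f_i(w)Y^i$.
The degree of $P(w,Y)$ may vary with $w$.
Every number counts as a root of the zero polynomial.

An \emph{exponential polynomial} in $n=(n_1,\dots,n_k)$ is a $\Qb$-linear combination of \emph{monomials} $n^e\lambda^n=\prod_i n_i^{e_i}\lambda_i^{n_i}$ with $e\in\bN^k$ and $\lambda\in(\Qb^\times)^k$.

\begin{definition}
A \emph{pattern} is a map
\[
  \pi\colon\bN^k\to\Sigma^*,\qquad \pi(n)=p_0q_1^{n_1}p_1\cdots q_k^{n_k}p_k,
\]
with $k\ge0$ and words $p_i$, $q_i$.
The polynomial $P$ is \emph{$F$-solvable along $\pi$} if there are an exponential polynomial $h$ and $M\ge1$ such that $h(n)\in F$ and $P(\pi(n),h(n))=0$ whenever all $n_i$ are positive multiples of $M$.
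\end{definition}

\begin{theorem}\label{t:main}
Let $F=K$ or $F=\Qb$, and let $P\in\cH[Y]$ have $F$-rational coefficients.
The following are equivalent.
\begin{enumerate}[label=\alph*)]
\item\label{m:rat} There is an $F$-rational series $h$ with $P(h)=0$.
\item\label{m:ring} There is a finitely generated subring $R\subseteq F$ such that $P(w,Y)$ has a root in $R$ for every $w\in\Sigma^*$.
\item\label{m:pattern} $P$ is $F$-solvable along every pattern.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:decide}
Given automata for the coefficients of $P$, it is decidable whether the conditions of Theorem~\ref{t:main} hold.
If they do, an automaton for $h$ is computable.
\end{theorem}

\begin{proof}
Run two searches in parallel.
The first enumerates automata over $F$ and tests, by the equivalence algorithm \cite{BR11}, whether their series satisfy $P(h)=0$.
The second enumerates patterns and looks for one along which $P$ is not $F$-solvable, using Corollary~\ref{c:pattern} below.
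By Theorem~\ref{t:main}, exactly one search succeeds.
\end{proof}

The two conjectures of Pisot take the following form.

\begin{corollary}[Quotients]\label{c:quotient}
Let $f$, $g$ be $K$-rational.
There is a $K$-rational series $h$ with $h(w)=g(w)/f(w)$ whenever $f(w)\ne0$ if and only if these quotients lie in a finitely generated ring.
This is decidable.
\end{corollary}

\begin{proof}
Take $P=f\cdot(fY-g)$.
\end{proof}

\begin{corollary}[Roots]\label{c:root}
Let $P$ be monic with $K$-rational coefficients.
Then $P(w,Y)$ has a root in $K$ for every $w$ if and only if $P$ has a $K$-rational root, and this is decidable.
In particular, a $K$-rational series whose values are $m$-th powers in $K$ is the $m$-th power of a $K$-rational series.
\end{corollary}

\begin{proof}
The values of the coefficients lie in a ring of $S$-integers of $K$.
This ring is finitely generated and normal, so it contains all roots in $K$ of all $P(w,Y)$.
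\end{proof}

An integer sequence $s$ is \emph{$k$-regular} if and only if $w\mapsto s([w]_k)$ is $\bQ$-rational, where $[w]_k$ is the number with base-$k$ digits $w$ \cite{AS92}, \cite[Chapters 5 and 7]{BR11}.
The first part of the next corollary answers the question of Allouche and Shallit.

\begin{corollary}
Let $s$ and $t$ be integer sequences.
\begin{enumerate}
\item If $s$ and $t$ are $k$-regular, and $t(n)$ is nonzero and divides $s(n)$ for all $n$, then $s/t$ is $k$-regular.
\item If $Q\in\bZ[Y]$ is injective on $\bQ$, for example $Q=Y^3$ or $Q=Y^3+Y$, and $Q(s)$ is $k$-regular, then so is $s$.
\end{enumerate}
\end{corollary}

\begin{proof}
For each $n$, the equations $t(n)Y=s(n)$ and $Q(Y)=Q(s(n))$ each have exactly one solution in $\bQ$, and it is an integer.
Apply Theorem~\ref{t:main} with $F=\bQ$ and $R=\bZ$.
\end{proof}

\begin{remark}\label{r:unambiguous}
Call a $K$-rational series $f$ \emph{P\'olya} if its nonzero values lie in a finitely generated group.
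By the $S$-unit theorem, this is condition~\ref{m:ring} for $f^2Y-f$.
By \cite[Theorem 1.2]{BS21} it characterizes the series of unambiguous automata.

Now let $x_1,\dots,x_d$ be the coordinates of $w\mapsto u\mu(w)$ in a minimal representation of $f$.
By \cite[Theorem 1.3]{BS21}, $f$ has a deterministic automaton if and only if the vectors $u\mu(w)$ lie on finitely many lines.
If they do, all $x_i$ and $x_i+x_j$ are P\'olya.
Conversely, if these series are P\'olya, then each ratio $x_i/x_j$ takes finitely many values, because $a+b=1$ has finitely many solutions in $S$-units.
Thus both problems of \cite{BS23} reduce to Corollary~\ref{c:quotient} with $g=1$.
\end{remark}

\begin{example}
The solution in \ref{m:rat} need not take its values in the ring $R$ of \ref{m:ring}.
Let $f(w)=2^{|w|_a}$ and $g(w)=2^{|w|_b}$, where $|w|_a$ counts the letters $a$ in $w$, and let $P=(fY-g)(gY-f)$.
Each $P(w,Y)$ has exactly one integer root.
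On $a^ib^j$ it is $2^{|i-j|}$, and this matrix has infinite rank.
So the integer roots do not form a rational series, although $g/f$ is a rational root of $P$.
\end{example}

It remains to prove Theorem~\ref{t:main}.
Section~\ref{s:exp} solves equations along one pattern.
Section~\ref{s:dense} shows that finitely many patterns are Zariski-dense in a finitely generated matrix monoid.
Section~\ref{s:germs} uses this to pass from patterns to all words.

\section{A single pattern}\label{s:exp}

In this section we extend the one-letter theorems to several commuting variables.
Related results for algebraic groups are in \cite{Cor07}; we derive the form we need directly.

The group $\bU$ of roots of unity is divisible, so $\Qb^\times=\bU\times\Lambda$ for a torsion-free divisible subgroup $\Lambda$, which we fix.
Let $\cE_k$ be the algebra spanned by the monomials $n^e\lambda^n$ with $\lambda\in\Lambda^k$.
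These monomials are linearly independent functions on $\bN^k$.
Hence $\cE_k\otimes\cE_l=\cE_{k+l}$, and $\cE_k$ is the directed union of the rings $\Qb[n][\Lambda_0^k]$ with $\Lambda_0\le\Lambda$ finitely generated.
Each of these is a Laurent polynomial ring over $\Qb[n]$, and so a factorial domain.

A \emph{box} is a set $c+M\bN^k$ with $c\in\bN^k$ and $M\ge1$.
The substitution $n\mapsto c+Mn$ is an automorphism of $\cE_k$.
It allows us to replace any given box by $\bN^k$.
In particular, an element of $\cE_k$ that vanishes on a box is zero.

Every exponential polynomial agrees with an element of $\cE_k$ on $M\bN^k$ for some $M$.
By the Jordan normal form, for each pattern $\pi$ and $f\in\cH$ there is therefore a unique $\pi^*f\in\cE_k$ that agrees with $f\circ\pi$ whenever all $n_i$ are positive multiples of a suitable $M$.
The map $\pi^*$ is an algebra homomorphism.
The polynomial $P$ is $\Qb$-solvable along $\pi$ if and only if $\pi^*P$ has a root in $\cE_k$.

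\begin{proposition}\label{p:commutative}
Let $P\in\cE_k[Y]$ and let $R\subseteq\Qb$ be a finitely generated ring.
If $P(n,Y)$ has a root in $R$ for all $n$ in some box, then $P$ has a root in $\cE_k$.
\end{proposition}

We use the following published results.

\begin{theorem}\label{t:unary}
Let $a,b,b_0,\dots,b_{m-1}$ be linear recurrence sequences over a number field $K$.
\begin{enumerate}
\item\label{u:quot} \textup{(\cite{Pou79,vdP88,Rum88})} If the quotients $a(n)/b(n)$ with $b(n)\ne0$ lie in a finitely generated ring, then there is a linear recurrence sequence $h$ with $h(n)=a(n)/b(n)$ whenever $b(n)\ne0$.
\item\label{u:monic} \textup{(\cite[Theorem 1.1]{FZ07})} If $Y^m+b_{m-1}(n)Y^{m-1}+\dots+b_0(n)$ has a root in $K$ for every $n$, then there is a linear recurrence sequence $h$ over $\Qb$ such that $h(n)$ is a root for every $n$.
\end{enumerate}
\end{theorem}

If the coefficients lie in $\cE_1$, then either equation even has a solution in $\cE_1$, since $h$ agrees with an element of $\cE_1$ on a box.

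\subsection{Bounding the roots}

\begin{lemma}\label{l:bounded}
Let $U\subseteq\cE_k$ be a finite-dimensional subspace and $m\ge1$.
There is a space $H\subseteq\cE_k$, spanned by finitely many monomials, that contains all roots in $\cE_k$ of all nonzero polynomials of degree at most $m$ with coefficients in $U$.
\end{lemma}

\begin{proof}
Let $U\subseteq\Qb[n][\Lambda_0^k]$ with $\Lambda_0$ finitely generated, and let $h\ne0$ be a root of such a polynomial $\sum_i f_iY^i$.
Every character $\chi\colon\Lambda^k/\Lambda_0^k\to\Qb^\times$ gives an automorphism $n^e\lambda^n\mapsto\chi(\lambda)n^e\lambda^n$ of $\cE_k$ that fixes $U$ pointwise.
So $h$ has at most $m$ images under these automorphisms.
Every $\lambda$ occurring in $h$ therefore has order at most $m$ modulo $\Lambda_0^k$.
Thus $h$ lies in the Laurent polynomial ring $\Qb[n][\Lambda_1^k]$, where $\Lambda_1=\{\lambda\in\Lambda:\lambda^{m!}\in\Lambda_0\}$.

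Let $\deg$ denote the highest, or the lowest, exponent of one of the variables of this ring.
Two of the nonzero terms $f_ih^i$ must have the same value of $\deg$.
Hence $\deg h=(\deg f_i-\deg f_j)/(j-i)$ for some $i\ne j$, and this is bounded in terms of $U$.
\end{proof}

\begin{corollary}\label{c:pattern}
It is decidable whether $P$ is $F$-solvable along a given pattern $\pi$.
\end{corollary}

\begin{proof}
We compute in $\cE_k$ by identifying $\Lambda$ with $\Qb^\times/\bU$.
Multiplicative relations between algebraic numbers are computable \cite{Mas88}.
So we can compute $\pi^*P$ and, if it is nonzero, the space $H$ of Lemma~\ref{l:bounded}.
Its finitely many roots in $H$ are found by solving polynomial equations for their coefficients.

For $F=K$ we must also test whether a root $h$ is $K$-valued on the positive multiples of some $M$.
This means that, for each of the finitely many conjugates $\sigma h$ of $h$ over $K$, the difference $h-\sigma h$ becomes zero when the bases are taken modulo $\bU$.
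\end{proof}

\subsection{Linear factors}

\begin{lemma}\label{l:linear}
Let $a,b\in\cE_k$ with $b\ne0$, and let $R\subseteq\Qb$ be a finitely generated ring.
\begin{enumerate}
\item\label{lin:zero} Every box contains a box on which $b$ has no zero.
\item\label{lin:int} If $a\notin b\,\cE_k$, then every box contains a box on which $b(n)\ne0$ and $a(n)/b(n)\notin R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may enlarge $R$ to a ring of $S$-integers that contains the coefficients of $a$ and $b$, and in which their bases are units.
Then $a$ and $b$ are periodic in each variable modulo every nonzero ideal of $R$.

\ref{lin:zero} Take $n$ in the box with $b(n)\ne0$ and a nonzero prime ideal not containing $b(n)$, and use periodicity.

\ref{lin:int} By \ref{lin:zero} we may assume that the box is $\bN^k$ and that $b$ has no zero on it.
If $a(n)/b(n)\notin R$ for one $n$, then some power of a nonzero prime ideal contains $b(n)$ but not $a(n)$, and this persists on a box.
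So suppose that $a/b$ maps $\bN^k$ into $R$.

For each $n'\in\bN^{k-1}$, Theorem~\ref{t:unary}.\ref{u:quot} shows that $a(\cdot,n')/b(\cdot,n')$ lies in $\cE_1$.
By Lemma~\ref{l:bounded}, all these quotients lie in the span of fixed monomials $e_1,\dots,e_t$ in $n_1$.
Regard $a,be_1,\dots,be_t$ as vectors over $\cE_{k-1}$ by expanding them in the monomials in $n_1$.
They become linearly dependent at every $n'$.
So all their minors of size $t+1$ vanish, and they are linearly dependent over $\cE_{k-1}$.
The $be_i$ are independent.
Hence $d_1a\in b\,\cE_k$ for some $d_1\ne0$ that does not depend on $n_1$.

In the same way $d_ia\in b\,\cE_k$ for some $d_i\ne0$ that does not depend on $n_i$.
These relations all hold in one factorial ring $\Qb[n][\Lambda_0^k]$.
There the reduced denominator of $a/b$ divides every $d_i$, and so it is a unit.
This contradicts $a\notin b\,\cE_k$.
\end{proof}

\subsection{Factors of higher degree}

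\begin{lemma}\label{l:hilbert}
Let $0\ne Q\in\cE_k[Y]$ and let $K$ be a number field.
If $Q(n,Y)$ has a root in $K$ for all $n$ in some box, then $Q$ has a root in $\Frac(\cE_k)$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial.
We may take the box to be $\bN^k$, and we may enlarge $K$.
The degree $m$ of $Q$ is positive.
Replacing $Q$ by $f^{m-1}Q(Y/f)$, where $f$ is the leading coefficient, we may assume that $Q$ is monic.
By Lemma~\ref{l:bounded} there are monomials $e_1,\dots,e_t\in\cE_1$ whose span contains all roots in $\cE_1$ of all the polynomials $Q_{n'}=Q(\cdot,n',Y)$, $n'\in\bN^{k-1}$.
Enlarge $K$ so that the $e_i$ are $K$-valued.

We claim that each $Q_{n'}$ has a root $\sum_ic_ie_i$ with $c\in K^t$.
Write $Q_{n'}=Q_0\prod_j(Y-h_j)$, where $h_j\in\cE_1$ and $Q_0$ is monic without roots in $\cE_1$.
If the claim fails, then for each $j$ some $\sigma_j\in\Gal(\Qb/K)$ moves the coefficient vector of $h_j$.
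Then $n_1\mapsto h_j(n_1)-\sigma_j(h_j(n_1))$ is a nonzero element of $\cE_1$.
By Lemma~\ref{l:linear}.\ref{lin:zero} there is a box on which no $h_j$ takes a value in $K$.
At every point of this box $Q_0$ has a root in $K$.
Theorem~\ref{t:unary}.\ref{u:monic}, applied over a larger number field, gives a root of $Q_0$ in $\cE_1$.
This contradiction proves the claim.

Now let $c_1,\dots,c_t$ be indeterminates, and expand $Q(\sum_ic_ie_i)$ in the monomials in $n_1$.
The coefficients generate an ideal $J\subseteq\cE_{k-1}[c]$.
Let $E=\Frac(\cE_{k-1})$, with algebraic closure $\overline E$.
The zeros of $J$ in $\overline E^t$ give distinct roots of $Q$ in the domain $\cE_1\otimes\overline E$.
So they form a finite set $Z$, which is stable under $\Gal(\overline E/E)$.
Choose a linear form $\ell$ with integer coefficients that is injective on $Z$.
By the Nullstellensatz there are $N\ge1$ and $0\ne D\in\cE_{k-1}$ such that
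\[
  Q'=D\prod_{z\in Z}(Y-\ell(z))^N
\]
has coefficients in $\cE_{k-1}$ and satisfies $Q'(\ell(c))\in J$.
By the claim, $Q'(n',Y)$ has a root in $K$ for every $n'$.
By induction, $\ell(z)\in E$ for some $z\in Z$.
This $z$ is fixed by the Galois group, so $\sum_iz_ie_i$ is a root of $Q$ in $\Frac(\cE_k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:commutative}]
Suppose that $P$ has no root in $\cE_k$.
Splitting off the roots in $\Frac(\cE_k)$ and clearing denominators gives
\[
  DP=Q\prod_j(b_jY-a_j)
\]
in $\cE_k[Y]$.
Here $D$ and the $b_j$ are nonzero elements of $\cE_k$, we have $a_j\notin b_j\cE_k$, and $Q$ has no root in $\Frac(\cE_k)$.
By Lemma~\ref{l:linear}.\ref{lin:int} we can shrink the box so that none of the linear factors has a root in $R$ at any of its points.
Then $Q$ has a root in $R$ at each of these points, contradicting Lemma~\ref{l:hilbert}.
\end{proof}

\section{Patterns in matrix monoids}\label{s:dense}

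Let $\mu\colon\Sigma^*\to M_d(K)$ be a homomorphism and $\cS=\mu(\Sigma^*)$.
We use the Zariski topology of $M_d(\Qb)$.
Call a set of matrices \emph{covered} if it lies in the closure of $\mu(q_1^*\cdots q_k^*)$ for some words $q_1,\dots,q_k$.
Finite subsets of $\cS$ are covered.
So are closures, products and finite unions of covered sets.

\begin{proposition}\label{p:covered}
The monoid $\cS$ is covered.
\end{proposition}

The proof follows the structure of the closure algorithms in \cite{DJK05,HOPW18,BS23}.
From them we take the treatment of groups by connected cyclic subgroups, the induction on the rank, and the use of exterior powers.

\subsection{Groups}

Let $t\in\cS$ with $\rank t^2=\rank t=r\ge1$.
The matrices with the same row space and column space as $t$ form a group $\GL(t)\cong\GL_r(\Qb)$.
Let $G_t$ be the closure of $\cS\cap\GL(t)$ in $\GL(t)$.
As a closed subsemigroup of an algebraic group, it is a group.

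\begin{lemma}\label{l:group}
The group $G_t$ is covered.
\end{lemma}

\begin{proof}
The eigenvalues of an element of $\cS$ generate a field of degree at most $d!$ over $K$, and such fields contain boundedly many roots of unity.
So there is an $M$ such that, for all $s\in\cS\cap\GL(t)$, the nonzero eigenvalues of $s^M$ generate a torsion-free group.
The entries of $s^{Mn}$, as functions of $n$, then lie in a domain.
Hence the closure of $\{s^{Mn}:n\ge1\}$ in $\GL(t)$ is a connected group, and it is covered.

Let $N$ have maximal dimension among the covered closed connected subgroups of $G_t$.
The group generated by two closed connected subgroups is closed and connected, and is a finite product of copies of them \cite[\S2.2]{Bor91}.
So $N$ contains every covered closed connected subgroup.

Let $s\in\cS\cap\GL(t)$.
Then $s^M\in N$.
The inverse $s^{-1}\in\GL(t)$ lies in the closure of the powers of $s$, so $sNs^{-1}$ is covered and hence equal to $N$.
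By density, $N$ is normal in $G_t$ and $G_t/N$ has finite exponent.
In characteristic zero such an algebraic group is finite.
Every coset of $N$ meets $\cS$, so $G_t$ is covered.
\end{proof}

\subsection{Induction on the rank}

\begin{proof}[Proof of Proposition~\ref{p:covered}]
Let $1\le r\le d$, and assume that the set $\cS_{>r}$ of elements of rank greater than $r$ is covered.
We show that the set of elements of rank $r$ is covered.
This suffices, as there is at most one element of rank $0$.

For a matrix $c$ of rank $r$, write $\bigwedge^rc=y_cx_c$ with a column $y_c$ and a row $x_c$ of length $D=\binom dr$.
Write $c\to c'$ if $x_cy_{c'}\ne0$.
A product $c_1\cdots c_n$ of matrices of rank $r$ has rank $r$ if and only if $c_1\to\dots\to c_n$.
In that case it has the column space of $c_1$ and the row space of $c_n$.

Among the $z\in\cS$ of rank $r$ with $z\to z$, choose a finite set $T$ whose $r$-th exterior powers span those of all such $z$.
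If $c\to z\to c'$ for such a $z$, then $x_c(\bigwedge^rz)y_{c'}\ne0$, and so $c\to t\to c'$ for some $t\in T$.

The set $C=(\cS_{>r}\cup\{I\})\mu(\Sigma)$ is covered.
Let $s=\mu(w)$ have rank $r$.
Repeatedly remove from $w$ the shortest nonempty prefix whose image has rank at most $r$.
This gives $s=c_1\cdots c_nc'$, where the $c_j\in C$ have rank $r$ and $c'\in\cS_{>r}\cup\{I\}$.
Call $j\in\{1,\dots,n-1\}$ \emph{recurrent} if $c_b\to c_a$ for some $a\le j<b$.

At most $2D+1$ indices are not recurrent.
Indeed, let $X_j$ be the span of the $x_{c_b}$ with $b\ge j$.
If $j\ge2$ is not recurrent, then $X_{j+1}y_{c_j}=0$, whereas $x_{c_{j-1}}y_{c_j}\ne0$.
So $X_{j+1}\subsetneq X_{j-1}$, and this happens at most $2D$ times.

For recurrent $j$, put $z_j=c_{j+1}\cdots c_b\,c_a\cdots c_j$.
This element of $\cS$ has rank $r$, with $z_j\to z_j$ and $c_j\to z_j\to c_{j+1}$.
So we can label $j$ by some $t\in T$ with $c_j\to t\to c_{j+1}$.
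Then $t\to z_j\to t$, and hence $tz_jt\in G_t$.

Suppose that $j\le l$ carry the same label $t$.
The product $c_j\cdots c_{l+1}$ has the column space of $c_jt$ and the row space of $tc_{l+1}$.
It therefore equals $c_jt\gamma tc_{l+1}$ for some $\gamma\in\GL(t)$.
Write $z_j=s'c_j$ and $z_l=c_{l+1}s''$ with $s',s''\in\cS$.
Then
\[
  (tz_jt)\,\gamma\,(tz_lt)=ts'(c_j\cdots c_{l+1})s''t\in\cS\cap\GL(t).
\]
Thus $\gamma\in G_t$, and $c_j\cdots c_{l+1}\in CG_tC$.

Now scan $c_1\cdots c_n$ from the left.
At a recurrent index $j$, split off $c_j\cdots c_{l+1}$, where $l$ is the last index with the same label.
At any other index, split off $c_j$ alone.
Each label is used at most once.
So $c_1\cdots c_n$ is a product of at most $|T|+2D+2$ elements of $C\cup\bigcup_{t\in T}CG_tC$.
This set is covered by Lemma~\ref{l:group}, and neither the set nor the bound depends on $s$.
\end{proof}

\section{From patterns to all words}\label{s:germs}

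We solve the equation locally on the free profinite monoid $\widehat{\Sigma^*}$; see \cite{Pin09} for background.
This is a compact metrizable monoid in which $\Sigma^*$ is dense.
Its clopen sets form a basis of the topology, and they correspond bijectively to the regular languages, by intersecting with $\Sigma^*$.
We call a regular language a \emph{neighborhood} of $\omega\in\widehat{\Sigma^*}$ if its closure contains $\omega$.
By continuity, if $L$ and $L'$ are neighborhoods of $\alpha$ and $\beta$, then $LL'$ is a neighborhood of $\alpha\beta$.
Conversely, every neighborhood of $\alpha\beta$ contains such a product.

\subsection{Germs of rational series}

\begin{definition}
The algebra $\cH_\omega$ of \emph{germs} at $\omega$ is the quotient of $\cH$ by the ideal of series that vanish on a neighborhood of $\omega$.
\end{definition}

The next proof uses the automaton on the components of the linear hull from \cite{BS21,BS23}.
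For a related result on supports, see \cite{RR84}.

\begin{lemma}\label{l:domain}
The algebra $\cH_\omega$ is a domain.
\end{lemma}

\begin{proof}
Neighborhoods are nonempty, so $\cH_\omega\ne0$.
Let $fg$ vanish on a neighborhood $L$.
Replacing $f$ by $1_Lf$, we may assume $fg=0$.
Write $f(w)=u\mu(w)v$ and $g(w)=u\mu(w)v'$ with common $u$ and $\mu$.
The linear hull is the smallest finite union of subspaces containing $u\mu(\Sigma^*)$.
It lies in $\ker v\cup\ker v'$, so each of its components lies in one of these two spaces.
Each $\mu(a)$, $a\in\Sigma$, maps every component into a component.
This yields a deterministic finite automaton whose state after reading $w$ is a component containing $u\mu(w)$.
So $\Sigma^*$ is a finite union of regular languages on each of which $f$ or $g$ vanishes.
One of them is a neighborhood of $\omega$.
\end{proof}

Fix a homomorphism $\mu\colon\Sigma^*\to M_d(\Qb)$.
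By Lemma~\ref{l:domain}, the germs of its entries generate the coordinate ring $\Qb[V_\omega]\subseteq\cH_\omega$ of an irreducible variety $V_\omega\subseteq M_d(\Qb)$.
The ideal of $V_\omega$ is finitely generated.
So $\omega$ has a neighborhood $L_\omega$ with $\mu(L_\omega)\subseteq V_\omega$.
A polynomial vanishing on $\mu(L_\omega)$ has germ zero, so $\mu(L_\omega)$ is dense in $V_\omega$.

\begin{lemma}\label{l:generic-pattern}
There is a pattern $\pi$ such that $\pi^*$, applied to polynomials in the entries of $\mu$, induces an embedding $\Qb[V_\omega]\hookrightarrow\cE_k$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a homomorphism onto a finite monoid of $0$-$1$ matrices that recognizes $L_\omega$.
Apply Proposition~\ref{p:covered} to $\mu\oplus\varphi$, obtaining $B=q_1^*\cdots q_l^*$.
Since $\varphi$ has finite image, $\mu(B\cap L_\omega)$ is dense in $\mu(L_\omega)$, and hence in $V_\omega$.

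Choose $M\ge d$ such that each $\varphi(q_i^M)$ is idempotent and the nonzero eigenvalues of each $\mu(q_i^M)$ lie in $\Lambda$.
Every exponent is either less than $M$ or of the form $c+Mn$ with $M\le c<2M$ and $n\in\bN$.
So $B$ is a finite union of images of patterns $\pi$ for which $\varphi\circ\pi$ is constant and the entries of $\mu\circ\pi$ lie in the corresponding $\cE_k$.
The set $B\cap L_\omega$ is the union of some of these images.
As $V_\omega$ is irreducible, one of them is mapped by $\mu$ to a dense subset of $V_\omega$.
\end{proof}

\subsection{Factorizations}

Let $\omega=\omega_1\cdots\omega_s$.
The algebra $\cH_{\omega_1}\otimes\dots\otimes\cH_{\omega_s}$ consists of the finite sums of functions $a_1(w_1)\cdots a_s(w_s)$ with $a_i\in\cH$, modulo those that vanish on a product of neighborhoods of the $\omega_i$.
For $f\in\cH$, the function $f(w_1\cdots w_s)$ is such a sum.
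It vanishes on a product of neighborhoods if and only if $f$ vanishes on a neighborhood of $\omega$.
We thus obtain an embedding
\[
  \cH_\omega\subseteq\cH_{\omega_1}\otimes\dots\otimes\cH_{\omega_s},
\]
compatible with refining the factorization.
Let $\Omega_\omega$ denote an algebraic closure of $\Frac(\cH_\omega)$.

\begin{definition}
A nonzero $P\in\cH_\omega[Y]$ with leading coefficient $f$ \emph{splits at} the factorization $\omega=\omega_1\cdots\omega_s$ if $P=f\prod_j(Y-h_j)$ with all $h_j\in\Omega_{\omega_1}\otimes\dots\otimes\Omega_{\omega_s}$.
\end{definition}

The $h_j$ are required to lie in the tensor product itself and not only in its fraction field.
For $s=2$ this says that they have finite rank as functions of a prefix and a suffix.

\begin{example}
Let $\omega=\lim a^{n!}$, so that $\omega=\omega\omega$ and $\cH_\omega\cong\cE_1$.
The embedding is $f(n)\mapsto f(n+n')$.
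The polynomial $Y^2-2^n$ splits at $\omega\omega$, with roots $\pm2^{n/2}\otimes2^{n'/2}$.
The polynomial $nY-1$ does not, since $1/(n+n')$ has infinite rank.
\end{example}

We need two general facts.
The second is a form of the equidivisibility of $\widehat{\Sigma^*}$ \cite{AC09}.

\begin{lemma}\label{l:algebraic}
Let $E_1,\dots,E_s$ be fields containing $\Qb$, let $A_i\subseteq E_i$ be subalgebras, and let $A_i'\subseteq E_i$ be the field of elements algebraic over $A_i$.
If $h\in\bigotimes_iE_i$ is algebraic over $\bigotimes_iA_i$, then $h\in\bigotimes_iA_i'$.
\end{lemma}

\begin{proof}
Write $h=\sum_ja_j\otimes b_j$ with $a_j\in E_1$ and linearly independent $b_j$.
Let $\partial$ be a derivation of $E_1$ that vanishes on $A_1$.
The derivation $\partial\otimes\mathrm{id}$ of the domain $\bigotimes_iE_i$ vanishes on $\bigotimes_iA_i$.
Since the characteristic is zero, it also vanishes on $h$.
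So $\partial a_j=0$ for all such $\partial$, which means $a_j\in A_1'$.
The same argument applies to the other factors.
\end{proof}

\begin{lemma}\label{l:refine}
Let $\omega=\alpha_j\beta_j$ for $j=1,\dots,s$.
After renumbering, there is a factorization $\omega=\omega_0\cdots\omega_s$ with $\alpha_j=\omega_0\cdots\omega_{j-1}$ and $\beta_j=\omega_j\cdots\omega_s$ for all $j$.
\end{lemma}

\begin{proof}
Choose neighborhoods $L_j$ of $\alpha_j$ and $L_j'$ of $\beta_j$ of diameter less than $1/n$.
Then $\bigcap_jL_jL_j'$ is a neighborhood of $\omega$, so it contains a word.
This word comes with $s$ cuts, which divide it into $s+1$ factors.
Let $n\to\infty$ along a subsequence on which the order of the cuts is constant and the factors converge.
\end{proof}

\subsection{Construction of an automaton}

The following is the key step.

\begin{proposition}\label{p:criterion}
Let $P\in\cH_\omega[Y]$ have degree $m\ge1$.
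If $P$ splits at every factorization $\omega=\alpha\beta$, then $P$ has a root in $\cH_\omega$.
\end{proposition}

The automaton we construct guesses a variety $W$ that contains the matrix of the unread suffix.
It stores a root of the equation as an algebraic function of a generic suffix $z\in W$, and it specializes this function with each letter read.
The splitting hypothesis will keep the stored functions inside a finite-dimensional space.

For an irreducible variety $W$, let $\Omega(W)$ be an algebraic closure of its function field.
We specialize by means of places.
Every homomorphism from a subring of a field $\Omega$ to an algebraically closed field $\Omega'$ extends to a \emph{place}, that is, to a homomorphism $\theta\colon\cO\to\Omega'$ on a valuation ring $\cO$ of $\Omega$ whose kernel is the maximal ideal \cite[Theorem 5.21]{AM69}.
Suppose that $\Omega$ is algebraically closed, that $Q\in\cO[Y]$, and that $\theta$ does not annihilate the leading coefficient of $Q$.
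Then the roots of $Q$ lie in $\cO$, and $\theta$ maps them onto the roots of $\theta(Q)$.

\begin{proof}[Proof of Proposition~\ref{p:criterion}]
Represent $P$ by a polynomial of degree $m$ in $\cH[Y]$, with leading coefficient $f$.
Choose $\mu$ such that all coefficients are linear functions of $\mu(w)$.
Then $P(x,Y)$ and $f(x)$ make sense for any matrix $x$.
For an irreducible variety $W\subseteq M_d(\Qb)$, let $P_{x,W}\in\Qb[W][Y]$ be the polynomial $P(xz,Y)$, where $z$ ranges over $W$.
Call $(x,W)$ \emph{admissible} if $f(xz)$ does not vanish identically on $W$.

\emph{Step 1: One factorization.}
Let $\omega=\alpha\beta$, and let $W\subseteq V_\beta$ be closed and irreducible.
We show that the roots of all $P_{x,W}$, with $x\in V_\alpha$ and $(x,W)$ admissible, span a finite-dimensional subspace of $\Omega(W)$.

The image of $P$ over $\cH_\alpha\otimes\cH_\beta$ is $P(xz,Y)$, viewed as a polynomial over $\Qb[V_\alpha]\otimes\Qb[V_\beta]$.
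By the hypothesis and Lemma~\ref{l:algebraic}, its roots lie in $\Omega(V_\alpha)\otimes H$ for some finite-dimensional $H\subseteq\Omega(V_\beta)$.

Fix $x\in V_\alpha$ with $(x,W)$ admissible.
Extend evaluation at $x$ to a place $\theta\colon\cO\to\Qb$ of $\Omega(V_\alpha)$.
Each root $h$ lies in $\cO\otimes H$.
Otherwise, dividing by a coordinate of least valuation, we could write $h=ch'$ with $\theta(c^{-1})=0$, with $h'\in\cO\otimes H$, and with $h''=(\theta\otimes\mathrm{id})(h')\ne0$.
Applying $\theta\otimes\mathrm{id}$ to $c^{-m}P(h)=0$ would give $f(xz)(h'')^m=0$ in the field $\Omega(V_\beta)$, contrary to admissibility.
So we can apply $\theta\otimes\mathrm{id}$ to the factorization of $P$, and all roots of $P_{x,V_\beta}$ lie in $H$.

Now extend the restriction map $\Qb[V_\beta]\to\Qb[W]$ to a place $\theta'\colon\cO'\to\Omega(W)$ of $\Omega(V_\beta)$.
This choice is independent of $x$.
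All roots of $P_{x,W}$ lie in the finite-dimensional space $\theta'(H\cap\cO')$.

\emph{Step 2: Finitely many factorizations suffice.}
The set of pairs $(\alpha,\beta)$ with $\alpha\beta=\omega$ is compact.
So it is contained in the union of the closures of finitely many sets $L_\alpha\times L_\beta$ with $\alpha\beta=\omega$.
The complement of this union is compact, and its image under multiplication misses $\omega$.
Hence $\omega$ has a neighborhood $L$ with the following property: if $pq\in L$, then $(p,q)$ lies in one of these finitely many sets $L_\alpha\times L_\beta$.

\emph{Step 3: The varieties to be guessed.}
Let $\varphi$ be a homomorphism onto a finite matrix monoid that recognizes the finitely many languages $L_\beta$ of Step~2.
The irreducible components of the closure of $(\mu\oplus\varphi)(\Sigma^*)$ have the form $Z_i=W_i\times\{\varphi_i\}$, where $W_i$ lies in the closure of $\mu(\varphi^{-1}(\varphi_i))$.
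Let $Z_1$ contain the identity.
For each letter $a$ and index $i$, choose an index $a\cdot i$ with $(\mu\oplus\varphi)(a)Z_i\subseteq Z_{a\cdot i}$.
Define $\iota(\varepsilon)=1$ and $\iota(aq)=a\cdot\iota(q)$.
Then $\mu(q)\in W_{\iota(q)}$ and $\varphi(q)=\varphi_{\iota(q)}$ for every word $q$.
In particular, $q\in L_\beta$ implies $W_{\iota(q)}\subseteq V_\beta$.

Let $pq\in L$ and $f(pq)\ne0$.
Then $(\mu(p),W_{\iota(q)})$ is admissible, as one sees at $z=\mu(q)$.
By Steps 1 and 2 there are finite-dimensional spaces $H_i\subseteq\Omega(W_i)$ such that, for all such $p$ and $q$,
\begin{equation}\label{e:finite}
  \text{all roots of }P_{\mu(p),W_{\iota(q)}}\text{ lie in }H_{\iota(q)}.
\end{equation}

\emph{Step 4: The weights.}
For each $a$ and $i$, the map $z\mapsto\mu(a)z$ gives a homomorphism $\Qb[W_{a\cdot i}]\to\Qb[W_i]$.
Extend it to a place $\theta_{a,i}$ of $\Omega(W_{a\cdot i})$ with values in $\Omega(W_i)$.
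Choose a $\Qb$-linear map $\rho_{a,i}\colon H_{a\cdot i}\to H_i$ that agrees with $\theta_{a,i}$ on the subspace $H_{a\cdot i}\cap\theta_{a,i}^{-1}(H_i)$.
Extend evaluation at $I\in W_1$ to a place of $\Omega(W_1)$.
Choose a linear form $\rho\colon H_1\to\Qb$ that agrees with this place wherever the place is defined.
Finally, let $\eta_i\in H_i$ be a root of $P_{I,W_i}$ if $H_i$ contains one, and let $\eta_i=0$ otherwise.

Consider the linear representation on $\bigoplus_iH_i$ with initial vector $\sum_i\eta_i$, in which $a$ sends $\xi\in H_j$ to $\sum_{i:\,a\cdot i=j}\rho_{a,i}(\xi)$.
Its final form is $\rho$ on $H_1$ and zero on the other summands.
For $w=a_1\cdots a_n$, the only sequence of indices that contributes is $i_j=\iota(a_{j+1}\cdots a_n)$.
So the series $h$ of this representation is given by
\[
  h(w)=\rho(\xi_n),\qquad\xi_0=\eta_{i_0},\qquad\xi_j=\rho_{a_j,i_j}(\xi_{j-1}).
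\]

Let $w\in L$ with $f(w)\ne0$, and put $P_j=P_{\mu(a_1\cdots a_j),W_{i_j}}$.
Each $P_j$ has degree $m$.
We claim that $\xi_j$ is a root of $P_j$.
For $j=0$ this follows from \eqref{e:finite} and the choice of $\eta_{i_0}$.
The place $\theta_{a_j,i_j}$ maps $P_{j-1}$ to $P_j$, so it maps the root $\xi_{j-1}$ to a root of $P_j$.
That root lies in $H_{i_j}$ by \eqref{e:finite}, and therefore equals $\xi_j$.
This proves the claim.

In the same way, $\rho(\xi_n)$ is a root of $P(w,Y)$.
Thus $f\cdot P(h)$ vanishes on $L$.
By Lemma~\ref{l:domain}, $P(h)=0$ in $\cH_\omega$.
\end{proof}

\subsection{One root gives all roots}

Proposition~\ref{p:criterion} needs all roots to have finite rank, whereas a pattern provides only one.
For irreducible polynomials these conditions turn out to be the same.

\begin{lemma}\label{l:normal}
The domain $\cH_\omega$ is normal.
\end{lemma}

\begin{proof}
Let $g/f\in\Frac(\cH_\omega)$ be integral over $\cH_\omega$.
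For every factorization $\omega=\alpha\beta$ it is integral over the normal domain $\Omega_\alpha\otimes\Omega_\beta$, and so lies in it.
Apply Proposition~\ref{p:criterion} to $fY-g$.
\end{proof}

\begin{lemma}\label{l:allroots}
Let $Q\in\cH_\omega[Y]$ be irreducible over $\Frac(\cH_\omega)$, and let $\omega=\omega_1\cdots\omega_s$.
If $Q$ has a root in $\bigotimes_i\Omega_{\omega_i}$, then $Q$ splits at this factorization.
\end{lemma}

\begin{proof}
Put $A=\bigotimes_i\cH_{\omega_i}$.
We first show that $Q$ remains irreducible over $\Frac(A)$.
For this we may rescale $Y$ and assume that $Q$ is monic.
Suppose $Q=Q'Q''$ with monic factors of positive degree.
By Lemma~\ref{l:normal}, $A$ is normal, so $Q',Q''\in A[Y]$.
Choose monic representatives.
The identity $Q=Q'Q''$ then holds at every point of some product $L_1\times\dots\times L_s$ of neighborhoods of the $\omega_i$.

For each $w\in L_1\cdots L_s$, select the factorization $w=w_1\cdots w_s$ with $w_i\in L_i$ whose sequence of lengths is lexicographically least.
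The selected marked words $w_1\#\cdots\#w_s$ form a regular language, since the selection is definable in monadic second-order logic.
For $a_i\in\cH$, the series that sends $w$ to $a_1(w_1)\cdots a_s(w_s)$, and is zero outside $L_1\cdots L_s$, is rational.
Indeed, it arises from the Cauchy product $a_1\#\cdots\#a_s$ by restricting to a regular language and erasing the $s-1$ markers.

Evaluating the coefficients of $Q'$ and $Q''$ at the selected factorizations therefore gives two polynomials in $\cH[Y]$.
On the neighborhood $L_1\cdots L_s$ of $\omega$ they are monic of positive degree, with product $Q$.
This contradicts irreducibility over $\Frac(\cH_\omega)$.

Embed $\bigotimes_i\Omega_{\omega_i}$ in an algebraic closure of $\Frac(A)$.
An automorphism of this closure over $\Frac(A)$ maps each $\Omega_{\omega_i}$ onto itself, and so preserves $\bigotimes_i\Omega_{\omega_i}$.
These automorphisms permute the roots of $Q$ transitively.
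\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

The implications \ref{m:rat}$\,\Rightarrow\,$\ref{m:ring} and \ref{m:rat}$\,\Rightarrow\,$\ref{m:pattern} are immediate.
A rational series takes its values in the ring generated by its weights, and along a pattern it is an exponential polynomial once all exponents are large.

To prove \ref{m:rat}, it suffices to find, for each $\omega$, an $F$-rational series whose germ at $\omega$ is a root of $P$.
By compactness, $\Sigma^*$ is then a disjoint union of finitely many regular languages $L_j$, with $F$-rational series $h_j$ such that $P(h_j)$ vanishes on $L_j$.
The series $\sum_j1_{L_j}h_j$ is a solution.
If the germ of $P$ at $\omega$ is zero there is nothing to do, so we assume that it is not.

\begin{proof}[The case $F=\Qb$]
\ref{m:ring}$\,\Rightarrow\,$\ref{m:pattern}
Apply Proposition~\ref{p:commutative} to $\pi^*P$.

\ref{m:pattern}$\,\Rightarrow\,$\ref{m:rat}
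Suppose that $P$ has no root in $\cH_\omega$.
Let $Q_1,\dots,Q_s\in\cH_\omega[Y]$, with $s\ge0$, be its irreducible factors over $\Frac(\cH_\omega)$, with denominators cleared.
By Proposition~\ref{p:criterion}, each $Q_j$ fails to split at some factorization $\omega=\alpha_j\beta_j$.
Let $\omega=\omega_0\cdots\omega_s$ be a common refinement as in Lemma~\ref{l:refine}.

Choose $\mu$ such that the coefficients of $P$ are linear in $\mu(w)$, and put $A_i=\Qb[V_{\omega_i}]$.
The image of $P$ over $\bigotimes_i\cH_{\omega_i}$ is nonzero and has coefficients in $\bigotimes_iA_i$.
Lemma~\ref{l:generic-pattern} gives patterns $\pi_i$ that embed $A_i$ in $\cE_{k_i}$.
Let $\pi=\pi_0\cdots\pi_s$ be their concatenation, in disjoint sets of variables.
Then $\pi^*P$ is the image of $P$ under the embedding $\bigotimes_iA_i\hookrightarrow\bigotimes_i\cE_{k_i}$.

By \ref{m:pattern}, $\pi^*P$ has a root in $\bigotimes_i\cE_{k_i}$.
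By Lemma~\ref{l:algebraic}, this root lies in $\bigotimes_iA_i'$, where $A_i'\subseteq\Frac(\cE_{k_i})$ is the field of elements algebraic over $A_i$.
Embedding $A_i'$ in $\Omega_{\omega_i}$ over $A_i$, we obtain a root of $P$ in $\bigotimes_i\Omega_{\omega_i}$.
It is a root of some $Q_j$; in particular $s\ge1$.
By Lemma~\ref{l:allroots}, this $Q_j$ splits at $\omega_0\cdots\omega_s$.
So its roots lie in $E\otimes E'$, where
\[
  E=\Frac\Big(\bigotimes_{i<j}\Omega_{\omega_i}\Big),\qquad E'=\Frac\Big(\bigotimes_{i\ge j}\Omega_{\omega_i}\Big).
\]
We have $\cH_{\alpha_j}\subseteq E$ and $\cH_{\beta_j}\subseteq E'$, and the roots are algebraic over $\cH_{\alpha_j}\otimes\cH_{\beta_j}$.
By Lemma~\ref{l:algebraic}, $Q_j$ splits at $\alpha_j\beta_j$.
This is a contradiction.
\end{proof}

\begin{proof}[The case $F=K$]
Assume \ref{m:ring} or \ref{m:pattern}.
In $\cH_\omega[Y]$, write $P=Q\prod_j(Y-h_j)$, where $Q$ has no root in $\cH_\omega$.
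The group $\Gal(\Qb/K)$ acts on the values of series, and hence on $\cH$ and $\cH_\omega$.
Suppose that it fixes some germ $h_j$.
Then the average of the finitely many conjugates of a representative is a $K$-rational series with germ $h_j$, and we are done.

Otherwise, choose $\sigma_j$ with $\sigma_jh_j\ne h_j$ for each $j$.
Then $D=\prod_j(h_j-\sigma_jh_j)$ is nonzero in $\cH_\omega$.
Choose representatives of $Q$ and the $h_j$, and a neighborhood $L$ on which the factorization of $P$ holds.
Put $P'=1_LDQ$.

Every root $y\in K$ of $P(w,Y)$ is a root of $P'(w,Y)$.
Indeed, if $w\in L$ and $Q(w,y)\ne0$, then $h_j(w)=y\in K$ for some $j$, and so $D(w)=0$.
Hence $P'$ satisfies \ref{m:ring} or \ref{m:pattern} over $\Qb$, and by the first case it has a root in $\cH$.
The germ of that root is a root of $Q$, a contradiction.
\end{proof}

\begin{remark}[Efficiency]
The proof of Theorem~\ref{t:decide} gives no bound on the running time or on the size of the solution.
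In particular, it does not improve the bounds of \cite{BLR24,JMP24} for the two problems in Remark~\ref{r:unambiguous}.
A bound would follow from effective versions of the compactness arguments in Section~\ref{s:germs}, and we leave this open.
\end{remark}

\end{document}
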